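# Decoherence restores classical mechanics down to $D\approx\hbar^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Physicists have long argued that a Lindblad evolution with phase-space diffusion $D$ follows the classical Fokker–Planck equation beyond the Ehrenfest time once $D\gg\hbar^2$. The known general theorems require $D\gg\hbar^{4/3}$, and a counterexample shows that this exponent is optimal if every coherent initial state is allowed. We prove that the offending states are exceptional. For every smooth Hamiltonian with bounded derivatives of order at least two, and every $D\ge\hbar^{2-\varepsilon}$, correspondence holds for most coherent states in every ball of radius $\hbar^{1/2-\varepsilon}$, up to time $c\log^2(1/\hbar)/\log\log(1/\hbar)$. For Anosov systems on the torus, expectation values agree on average for all times. The exponent $2$ is optimal. Below $\hbar^{4/3}$, the general time scale is optimal up to the $\log\log$ factor.

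## 1. Introduction

### 1.1 Setting

Write $z=(x,p)\in\mathbb R^{2d}$. Let $H(t,z)$ be real, smooth in $z$ and piecewise continuous in $t$, with

$$|\partial_z^\beta H|\le C_\beta\qquad(|\beta|\ge2).\tag{1.1}$$

With hats denoting Weyl quantization, we compare

$$\partial_t\rho=-\frac i\hbar[\hat H,\rho]-\frac D{2\hbar^2}\sum_a\big[(B\hat z)_a,[(B\hat z)_a,\rho]\big],\tag{1.2}$$

$$\partial_tf=\{H,f\}+\frac D2\sum_a\big\{(Bz)_a,\{(Bz)_a,f\}\big\}\tag{1.3}$$

in the two standard cases:

* **(I)** $Bz=z$, which is isotropic diffusion.
* **(II)** $Bz=x$ and $H=\frac12|p|^2+V(t,x)$. This is the Zurek–Paz model, with degenerate diffusion.

Both equations are solved by averaging the evolution generated by $H+\sqrt D\,\dot W\cdot Bz$ over a Brownian motion $W$. Concretely, let $J$ be the symplectic matrix and $\xi=\sqrt D\,JB^TW$. One evolves with $H(t,\cdot+\xi(t))$, translates by $\xi(t)$, and averages. We take this standard representation as the meaning of the solutions.

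Let $G(z)=(\pi\hbar)^{-d}e^{-|z|^2/\hbar}$. Start (1.2) from the coherent state at $z$, and (1.3) from its Wigner function $G(\cdot-z)$. Define

$$\mathsf Q_t^z=G*\mathrm{Wigner}(\rho_t),\qquad \mathsf C_t^z=G*f_t,\qquad \delta_t(z)=\|\mathsf Q_t^z-\mathsf C_t^z\|_{L^1}.$$

Thus $\mathsf Q_t^z$ is the Husimi density, and $\delta_t$ compares the evolutions at the resolution of one Planck cell. In particular, for $a\in C_b^\infty$,

$$\Big|\operatorname{tr}(\rho_t\hat a)-\int af_t\Big|\le\|a\|_\infty\,\delta_t(z)+O_a(\hbar).$$

### 1.2 Previous results

The environment destroys coherence over distances larger than $\hbar/\sqrt D$. This underlies the heuristic criterion $D\gg\hbar^2$ for classical behaviour, due to Zurek, Paz and Kolovsky [6, 7].

Hernández, Ranard and Riedel [1] proved a bound which, in case (I), gives

$$\delta_t(z)\le Ct\,(\hbar^2D^{-3/2}+\hbar^{1/2}).$$

This is useful when $D\gg\hbar^{4/3}$. Galkowski and Zworski [3] proved Hilbert–Schmidt estimates in the same range, and Li [4] proved trace-norm estimates for stronger noise. Smith [5] extended these results to case (II), again with $D\gg\hbar^{4/3}$. For noisy Anosov maps, Fannjiang, Nonnenmacher and Wołowski [8] matched quantum and classical relaxation times. They reached the scale $D\sim\hbar^2$ for linear maps.

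In [2], Hernández, Ranard and Riedel constructed a time-dependent Hamiltonian and a coherent state for which correspondence fails at the Ehrenfest time whenever $D\ll\hbar^{4/3}/\log(1/\hbar)$. They concluded that $\hbar^{4/3}$ is the threshold, and left open what happens in more generic situations.

### 1.3 New results

Throughout, $L=\log(1/\hbar)$.

**Theorem 1.** *Fix $d$, the constants in (1.1), and $\varepsilon\in(0,\frac12)$. There are $c,\hbar_0>0$ such that the following holds in cases (I) and (II). Suppose*

$$\hbar\le\hbar_0,\qquad D\ge\hbar^{2-\varepsilon},\qquad 0\le t\le t_*:=cL^2/\log L.$$

*Then every ball $\mathcal B\subset\mathbb R^{2d}$ of radius at least $\hbar^{1/2-\varepsilon}$ satisfies*

$$\frac1{|\mathcal B|}\int_{\mathcal B}\delta_t(z)\,dz\le\hbar^{\varepsilon/200}.$$

No hyperbolicity, mixing or genericity is assumed. The time $t_*$ eventually exceeds every fixed multiple of the Ehrenfest time.

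**Corollary.** *Take any quantum state and average it over Gaussian phase-space displacements of standard deviation $s\ge\hbar^{1/2-\varepsilon}$. Start (1.2) from the result and (1.3) from its Wigner function. For $D$ and $t$ as in Theorem 1,*

$$\|G*(\mathrm{Wigner}(\rho_t)-f_t)\|_{L^1}\le C\hbar^{\varepsilon/200}.$$

Indeed, this initial state is a mixture of coherent states. The weight is a Husimi density convolved with a Gaussian of variance $s^2-\hbar$, so it is at most a constant times a mixture of uniform distributions on balls of radius $s$.

For chaotic systems the time restriction can be removed. Call $H$ *toral* if on each interval $[j,j+1]$ it is either $\mathbb Z^{2d}$-periodic in $z$, or a quadratic form whose time-one map lies in $\mathrm{Sp}(2d,\mathbb Z)$. This includes nonlinear perturbations of cat maps. For integers $s\le t$, let $\mathcal C_{s,t}$ be the classical propagator of observables on $\mathbb T^{2d}$. Let $L_0^2$ denote the mean-zero functions.

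**Theorem 2.** *In case (I), let $H$ be toral and $D\ge\hbar^{2-\varepsilon}$. Put $T=\lfloor t_*/2\rfloor$ and $\kappa=\sup_{s\in\mathbb N}\|\mathcal C_{s,s+T}\|_{L_0^2\to L_0^2}$. For every measurable periodic $a$ with $|a|\le1$,*

$$\sup_{t\in\mathbb N}\int_{\mathbb T^{2d}}\Big|\int a\,(\mathsf Q_t^z-\mathsf C_t^z)\Big|\,dz\le C\hbar^{\varepsilon/400}+2\kappa.$$

*If $H$ is fixed, has an integer period in time, and its period map is Anosov, then $\kappa=O(\hbar^\infty)$ for $\hbar^{2-\varepsilon}\le D\le\hbar^\varepsilon$.*

The next theorem shows that both scales in Theorem 1 are essentially optimal. As in [2], its Hamiltonians depend on $t$ and $\hbar$, within a fixed class (1.1).

**Theorem 3.** *Consider case (I), with $\hbar$ small.*

1. *For $d=1$ there are $c_0>0$, a Hamiltonian and a time $t=L+O(1)$ such that $\delta_t(z)\ge\frac12$ for all $z$ and all $D\le c_0\hbar^2$.*
2. *Let $d=3$ and $\eta>0$. For every sufficiently small $\varepsilon>0$ there are a Hamiltonian and a time $t=O(L^2)$ such that $\delta_t(z)\ge\frac12$ for all $|z|\le\hbar^{1/2-\varepsilon}$ and all $D\le\hbar^{4/3+\eta}$.*

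For typical states in the sense of Theorem 1, with small $\varepsilon$ and the worst Hamiltonian in dimension $d\ge3$, there are therefore three regimes.

| $D=\hbar^b$ | Duration of correspondence |
|---|---|
| $b>2$ | $O(L)$ |
| $4/3<b<2$ | between $cL^2/\log L$ and $CL^2$ |
| $b<4/3$ | at least a power of $1/\hbar$, by [1] |

Unlike [1], we do not treat friction or nonlinear Lindblad operators.

### 1.4 Method

Below $\hbar^{4/3}$, Gaussian wave packets bend before they decohere, so the method of [1] cannot apply. We instead purify the initial ensemble and part of the noise. The total state is then a WKB state on a Lagrangian manifold in a larger phase space.

The environment records the trajectory, and this separates the sheets that folding would otherwise bring together. The main geometric result, Proposition 4.4, says that near most of its points the manifold is a single, almost flat sheet on a scale much larger than a Planck cell. The WKB approximation then holds without interference terms.

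The repeated use of Taylor polynomials is inspired by Yomdin [10]. Superpositions of coherent states along Lagrangian manifolds are classical (see [11]). The integration by parts in §5 follows the idea used for the Herman–Kluk propagator in [12].

## 2. Reduction to a closed system

Set

$$R=\hbar^{-\varepsilon/4},\qquad r_0=R^{1/4},\qquad r_1=R^{1/8},\qquad\sigma=\hbar R^2.$$

The hypothesis on the noise reads $D\ge\sigma^2$. In §§2–5, constants $C$ depend only on $d$, $\varepsilon$ and (1.1). In particular they do not depend on the constant $c$ in $t_*$, which is chosen last.

Let $\omega_0$ be the centred Gaussian density on $\mathbb R^{2d}$ with covariance $R^2I$. It suffices to prove, for every $z_0$, that

$$\int\omega_0(Z)\,\delta_t(z_0+\sqrt\hbar Z)\,dZ\le\hbar^{\varepsilon/150}.\tag{2.1}$$

This is because the indicator of a ball of radius at least $R$ is at most $C$ times its convolution with $\omega_0$.

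### 2.1 Making $H$ analytic

Convolve $H$, at scale $R^{-1/2}$, with a real function whose Fourier transform lies in $C_c^\infty$ and equals $1$ near zero. This preserves quadratic polynomials and the form (II). By Taylor's theorem it changes $H$ by $O(\hbar^\infty)$ in $C_b^\infty$.

For $t\le t_*$, the quantum state changes by $O(\hbar^\infty)$ in trace norm, by the Calderón–Vaillancourt theorem and Duhamel's formula. The classical drift changes by $O(\hbar^\infty)$, and only in the directions of the noise. Girsanov's theorem and Pinsker's inequality show that the classical law changes by $O(\hbar^\infty)$ in total variation.

We may therefore assume that $H$ is holomorphic on $|\operatorname{Im}z|\le R^{-1/2}$ and satisfies (1.1) there. Let $C_1\ge1$ bound its Hessian on this strip.

### 2.2 Keeping finitely many noise variables

Define

$$e^{C_1\tau}=R^{1/8},\qquad t_j=(j-1)\tau,\qquad n=\lfloor t_*/\tau\rfloor+1,\qquad N=2d(n+1).$$

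For small $\hbar$ we have $4\le N\le L$. We write $A\lesssim A'$ for $A\le L^{CN}A'$. Since $\tau$ is a fixed multiple of $L$,

$$L^{CN}\le L^{C'}\hbar^{-C'c}.\tag{2.2}$$

Fix a small constant $\tau_0>0$. Let $e(s)$ be the following matrix function, supported in $[0,\tau_0]$, whose $2d$ columns are orthonormal in $L^2$.

* In case (I), $e=\tau_0^{-1/2}I$.
* In case (II), $e=(e_0I_d,\ e_1I_d)$, where $e_0,e_1$ are an orthonormal basis of the affine functions on $[0,\tau_0]$.

Since $D\ge\sigma^2$, we can realize the noise as

$$\sqrt D\,W(t)=\sigma\sum_{j=1}^n\int_0^te(s-t_j)w_j\,ds+\widetilde W(t).$$

Here the $w_j\in\mathbb R^{2d}$ are independent standard Gaussians, and $\widetilde W$ is continuous and independent of them.

Condition on $\widetilde W$ and translate by $z_0+JB^T\widetilde W(t)$. This moves the quantum and classical densities equally. It replaces $H$ by a time-dependent translate, which we again call $H$. By convexity, it suffices to prove (2.1), uniformly and with $z_0=0$, for the evolutions generated by

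$$H(t,z)+\sigma\sum_j\big(e(t-t_j)w_j\big)\cdot Bz,\tag{2.3}$$

averaged over $w$.

### 2.3 The enlarged phase space

Use the coordinate $Z=z/\sqrt\hbar$, in which Planck's constant is $1$. Add a static reference copy of the system, and environment positions and momenta $(v_j,\zeta_j)\in\mathbb R^{2d}\times\mathbb R^{2d}$ for $1\le j\le n$. On the resulting phase space $\mathbb R^{2N}$ put

$$\mathbf H=\hbar^{-1}H(t,\sqrt\hbar Z)+R\sqrt\hbar\sum_j\big(e(t-t_j)v_j\big)\cdot BZ.$$

Its Hessian is bounded independently of $N$. Its derivatives of order at least three are $O(\sqrt\hbar)$ and involve only $Z$. Each $v_j$ is conserved, and fixing $v_j=Rw_j$ gives (2.3), both classically and quantum mechanically.

Let $\mu$ be the centred Gaussian measure with covariance $R^2I$ on $u=(u_0,\dots,u_n)\in\mathbb R^N$. Its density $\omega$ is an entire function. Let $X_t(u)$ be the trajectory of $\mathbf H$ starting at

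$$X_0(u)=\big(\bar u_0,\ u_0,\ (u_1,0),\dots,(u_n,0)\big),$$

where the bar reverses momentum. Each $X_t$ is a Lagrangian embedding, and

$$X_t(u)=\big(\bar u_0,\ Z(t),\ (u_j,\zeta_j(t))_{j\le n}\big),\qquad \zeta_j(t)=-R\int_0^te(s-t_j)^TBz(s)\,ds.$$

Here $z=\sqrt\hbar Z$ solves

$$\dot z=J\nabla H(t,z)+\hbar R\,JB^T\sum_je(t-t_j)u_j.\tag{2.4}$$

The momenta $\zeta_j$ record the trajectory. To express this, put

$$E_j(u)=\big(u,Rz(t_1),\dots,Rz(t_j)\big),\qquad E^t=(E_j,Z(t))\quad\text{for }t_j\le t<t_{j+1}.$$

**Lemma 2.1.** *If $\tau_0$ is small enough, then for all real $u,u'$,*

$$|E^t(u)-E^t(u')|\le C|X_t(u)-X_t(u')|.$$

*Proof.* The difference $\Delta z$ of two solutions satisfies a linear equation with bounded coefficients. On $[t_i,t_i+\tau_0]$, the forcing contributes $O(\hbar R|\Delta u_i|)$. Consider the homogeneous part.

In case (I) it equals $\Delta z(t_i)+O(\tau_0|\Delta z(t_i)|)$. In case (II), its position component at time $t_i+s$ is

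$$\Delta x(t_i)+s\Delta p(t_i)+O(\tau_0^2|\Delta z(t_i)|).$$

The affine term has $L^2[0,\tau_0]$ norm at least $C^{-1}\tau_0^{3/2}|\Delta z(t_i)|$, and the error has norm $O(\tau_0^{5/2}|\Delta z(t_i)|)$.

For small fixed $\tau_0$, both cases therefore give

$$R|\Delta z(t_i)|\le C\big(|\Delta\zeta_i(t)|+|\Delta u_i|\big)\qquad\text{if }t\ge t_i+\tau_0.$$

If instead $t_i\le t<t_i+\tau_0$, solving backwards gives $R|\Delta z(t_i)|\le C(|\Delta Z(t)|+|\Delta u_i|)$, since $R\sqrt\hbar\le1$. Square and sum over $i$. ∎

## 3. Two elementary lemmas

The first is a Remez-type estimate. We need its constant to be polynomial in the dimension.

**Lemma 3.1.** *Let $q$ be a real polynomial of degree at most $k$ on $\mathbb R^N$, and let $0<\theta<1$. In any real ball of radius $\rho$, all $y$ outside a set of relative measure at most $300(Nk)^3\theta$ satisfy*

$$|q(y+v)-q(y)|\le\tfrac1{10}|q(y)|\qquad(v\in\mathbb C^N,\ |v|\le\theta\rho).$$

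*Proof.* Rescale to $\rho=1$. For a scalar polynomial $f$ of one variable and degree at most $k$, the set $\{|f'|>\lambda|f|\}$ lies within distance $k/\lambda$ of the roots. Its length is at most $2k^2/\lambda$.

For a polynomial with values in a Euclidean space, the length is at most $24k^2/\lambda$. Indeed, let $g$ be a standard Gaussian vector. At a point where $|f'|>\lambda|f|$, we have $|g\cdot f'|\ge|f'|/3$ and $|g\cdot f|\le2|f|$ with probability greater than $\frac12$. Apply Fubini's theorem and the scalar bound with $\lambda/6$.

Now apply this to the tensors $\nabla^jq$, $0\le j<k$, on lines parallel to the coordinate axes. The volume ratio of the unit balls in $\mathbb R^{N-1}$ and $\mathbb R^N$ is at most $N$. Hence, outside a set of relative measure $24N^2k^3/\lambda$,

$$|\nabla^{j+1}q|\le\sqrt N\lambda|\nabla^jq|\qquad\text{for all }j.$$

At these points Taylor's formula gives $|q(y+v)-q(y)|\le(e^{\sqrt N\lambda|v|}-1)|q(y)|$. Take $\lambda=1/(11\sqrt N\theta)$. ∎

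The second is an injectivity criterion in the spirit of Gale and Nikaidô [13].

**Lemma 3.2.** *Let $f$ be a smooth map from the cube $|x-x^0|_\infty\le3^ls$ in $\mathbb R^l$ to $\mathbb R^l$, and let $A$ be an invertible $l\times l$ matrix. Suppose every minor $q(x)$ of $df(x)$ and the corresponding minor $q_A$ of $A$ satisfy $|q(x)-q_A|\le|q_A|/10$. Then $f(x)\ne f(x^0)$ for $0<|x-x^0|_\infty\le s$.*

*Proof.* Order the columns successively so that the $i$th leading minor of $A$ has the largest modulus among the minors with rows $1,\dots,i$ and columns $1,\dots,i-1,j$, for $j\ge i$. All leading minors are then nonzero.

Consider the box $|x_i-x_i^0|\le3^{l-i}s$. We show by induction that its subset $\Sigma_i$, on which $f_1,\dots,f_i$ take their values at $x^0$, is a smooth graph over the whole box of the variables $x_{i+1},\dots,x_l$.

Regard $f_i|_{\Sigma_{i-1}}$ as a function $g$ of $x_i,\dots,x_l$. Its partial derivatives are the minors of $df$ just described, divided by the $(i-1)$st leading minor. Thus $\partial_ig\ne0$ and $|\partial_jg|\le2|\partial_ig|$ for $j>i$.

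Since $2\sum_{j>i}3^{l-j}<3^{l-i}$, integration along segments from $x^0$ shows that $g-g(x^0)$ has opposite strict signs on the two faces $x_i=x_i^0\pm3^{l-i}s$. It therefore has exactly one zero on each segment in the $x_i$ direction. The implicit function theorem completes the induction. Finally, $\Sigma_l=\{x^0\}$. ∎

## 4. The Lagrangian manifold stays unfolded

### 4.1 The regularity radius

A *graph map* is a real-analytic map $E$ from $\mathbb R^N$ to a Euclidean space whose components include those of $u$, up to sign. The maps $E_j$, $E^t$ and $X_t$ are graph maps.

Let $\mathbb B_r$ be the ball of radius $r$ about $0$ in $\mathbb C^N$. A *chart at $u$* is a holomorphic map $\phi:\mathbb B_r\to\mathbb C^N$, with $r\le r_0$ and $\phi(0)=u$, which is real on real points and for which $\Gamma=E\circ\phi$ extends holomorphically to $\mathbb B_r$. Its *density* is $m=(\omega\circ\phi)\det d\phi$. The chart is *good* if:

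* **(G1)** $\|d\Gamma-O\|\le1/N$ on $\mathbb B_r$, for some real linear isometry $O$.
* **(G2)** $|m(y)|\le2|m(y')|$ for all $y,y'\in\mathbb B_r$.
* **(G3)** Every $u'\in\mathbb R^N$ with $|E(u')-E(u)|<r/2$ equals $\phi(y)$ for a real $y\in\mathbb B_r$.

Condition (G3) excludes other nearby sheets. Let $r_E(u)$ be the supremum of the radii of good charts at $u$.

By (G1), $\Gamma$ changes distances by a factor between $1-1/N$ and $1+1/N$. It follows that good charts can be restricted to smaller radii. They can also be recentred at $u'$, at a cost of $2|E(u')-E(u)|$ in radius. Hence

$$|r_E(u)-r_E(u')|\le2|E(u)-E(u')|.\tag{4.1}$$

**Lemma 4.1.** *Let $A\ge2$. Suppose a chart of radius $r$ at $u$ has the following properties:*

* *$\|d\Gamma\|\le A$ and $|m|\le A|m(0)|$ on $\mathbb B_r$.*
* *$|d\Gamma(0)v|\ge|v|/A$ for real $v$.*
* *Every $u'$ with $|E(u')-E(u)|<r/A$ equals $\phi(y)$ for a real $y$ with $|y|\le A|E(u')-E(u)|$.*

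*Then $r_E(u)\ge r/(6NA^5)$.*

*Proof.* Choose a real matrix $S$ such that $d\Gamma(0)S$ is an isometry. Then $\|S^{\pm1}\|\le A$. By the Schwarz lemma,

$$\|d\Gamma(Sy)S-d\Gamma(0)S\|\le\frac{2A^3|y|}r,\qquad\Big|\frac{m(Sy)}{m(0)}-1\Big|\le\frac{2A^2|y|}r.$$

So $\phi\circ S$ satisfies (G1) and (G2) with radius $r'=r/(6NA^3)$.

If $|E(u')-E(u)|<r'/A^2$, then $u'=\phi(Sy)$ with $|y|<r'$, and (G1) improves this to $|y|\le2|E(u')-E(u)|$. Thus the restriction to radius $r'/A^2$ is good. ∎

Applying the lemma to $\phi(y)=u+y$ on a small ball shows that $r_E>0$ everywhere.

The next lemma reduces global averages to averages in charts.

**Lemma 4.2.** *Let $h\ge0$ and $b\ge0$ be measurable. Suppose that for each $u$ there is a good chart $\phi$ at $u$, of radius $r_E(u)/2$, such that the mean of $h\circ\phi$ over the real ball*

$$|y|<\rho:=\frac{r_E(u)}{20(N-1)}$$

*is at most $b(u)$. Then $\int h\,d\mu\le C\int b\,d\mu$, with an absolute constant $C$.*

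*Proof.* Write $U(u,s)=\{u':|E(u')-E(u)|<s\}$. Suppose $s$ and $|E(u')-E(u)|$ are both at most $r_E(u)/10$. In the chart at $u$, the set $U(u',s)$ lies between concentric balls of radii $s/(1\pm1/N)$. By (G2), up to absolute constants,

$$\mu(U(u',s))\asymp|m(0)|\,s^N\operatorname{vol}\{y\in\mathbb R^N:|y|<1\}.\tag{4.2}$$

Put $s(u)=r_E(u)/(20N)$ and $U_u=U(u,s(u))$. By the same comparison, the $\mu$-mean of $h$ over $U_u$ is at most $Cb(u)$.

Fix $u'$ and let $U'=U(u',(1-1/N)s(u'))$. For $u\in U'$, (4.1) gives $|s(u)/s(u')-1|\le1/(10N)$. Hence $u'\in U_u$, and $\mu(U_u)\asymp\mu(U')$ by (4.2) in the chart at $u'$. Consequently

$$\int\frac{\mathbf 1_{U_u}(u')}{\mu(U_u)}\,d\mu(u)\ge\frac1C.$$

Multiply by $h(u')$ and integrate with respect to $\mu$. ∎

### 4.2 Adding one more record

The key point is that adding $2d$ coordinates costs only a power of $L$, even if their derivatives are as large as $1/\hbar$.

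**Proposition 4.3.** *Let $E$ be a graph map and let $F:\mathbb R^N\to\mathbb R^{2d}$ be real analytic. Suppose that, in every good chart for $E$, the function $F\circ\phi$ extends holomorphically with $\|d(F\circ\phi)\|\le1/\hbar$. Then $E'=(E,F)$ satisfies*

$$\int r_{E'}^{-1/2}\,d\mu\le L^C\int r_E^{-1/2}\,d\mu.$$

*Proof.* Fix $u$ and a good chart $\phi$ at $u$ of radius $r=r_E(u)/2$. Let $\rho\le r/30$ be as in Lemma 4.2, and put $f=F\circ\phi$. By Cauchy's estimates, a Taylor polynomial $P$ of $f$, of degree $O(L)$, satisfies

$$\|d(f-P)\|\le\tfrac12\quad\text{on }\mathbb B_{r/2}.\tag{4.3}$$

Let $\Pi(y)=(y,P(y))$. The matrix $d\Pi$ has $\binom{N+2d}{2d}\le L^C$ maximal minors. Up to sign, they are $1$ and the minors of $dP$, so they have degree $O(L)$.

Fix $\theta\in(0,1)$. Apply Lemma 3.1 to these minors. For all real $y_*$ in the ball $|y_*|<\rho$, outside a set of relative measure $L^C\theta$, every maximal minor $q$ satisfies

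$$|q(y)-q(y_*)|\le\tfrac1{10}|q(y_*)|\qquad(y\in y_*+\mathbb B_{\theta\rho}).\tag{4.4}$$

Fix such a $y_*$ and put $u_*=\phi(y_*)$. We claim that

$$r_{E'}(u_*)\ge\theta rL^{-C}.\tag{4.5}$$

*Construction of a chart.* Let $h$ consist of the $N$ components of $\Pi$ whose minor has the largest modulus at $y_*$. By Cramer's rule and (4.4), all entries of $d\Pi\,(dh)^{-1}$ have modulus at most $11/9$ on $y_*+\mathbb B_{\theta\rho}$. Thus

$$\|(dh)^{-1}\|\le\|d\Pi\,(dh)^{-1}\|\le2N.$$

Lifting rays gives a holomorphic map $\psi$ on $\mathbb B_{\theta\rho/(2N)}$ with

$$\psi(0)=y_*,\qquad h(\psi(v))=h(y_*)+v.$$

It is $2N$-Lipschitz and real on real points.

Then $\phi\circ\psi$ is a chart for $E'$ at $u_*$, with $\Gamma'=(\Gamma,f)\circ\psi$. By (G1) and (4.3), $\|d\Gamma'\|\le CN$ and $|d\Gamma'(0)v|\ge|v|/3$. Its density is $m'=(m/\det dh)\circ\psi$, so $|m'|\le3|m'(0)|$ by (G2) and (4.4).

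*Absence of other sheets.* Suppose $s:=|E'(u')-E'(u_*)|<\theta\rho/(CN^2)$, with $C$ large. By (G3) and (G1), $u'=\phi(y')$ for a real $y'$ with $|y'-y_*|\le2s$. By (4.3), the vector $v=h(y')-h(y_*)$ has $|v|\le3s$.

The points $y'$ and $\psi(v)$ have the same image under $h$, and both lie within $6Ns$ of $y_*$. All but $l\le2d$ components of $h$ are coordinates of $y$. The two points therefore differ only in the remaining $l$ coordinates.

Apply Lemma 3.2 in these coordinates to the remaining $l$ components of $h$. The required cube lies in $y_*+\mathbb B_{\theta\rho}$, and (4.4) supplies the hypothesis on minors. We conclude that $y'=\psi(v)$.

Lemma 4.1 now applies with $A=CN$ and proves (4.5). For every $\theta$, the exceptional set in (4.5) has relative measure at most $L^C\theta$. Integrating this tail bound shows that the mean of $r_{E'}^{-1/2}\circ\phi$ over $|y|<\rho$ is at most $L^Cr^{-1/2}$. Lemma 4.2 finishes the proof. ∎

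### 4.3 Iteration

Write $\mathsf r_t=r_{X_t}$.

**Proposition 4.4.** *For $0\le t\le t_*$,*

$$\mu\{\mathsf r_t<3r_1\}\lesssim R^{-1/16}.\tag{4.6}$$

*Moreover, if $|s-t|\le1$, then*

$$\mathsf r_s\ge\mathsf r_t/(CN).\tag{4.7}$$

*Proof.* For $E_0(u)=u$, the chart $u+y$ is good with radius $\min\{r_0,\ R^2/(C(R+|u|))\}$. Thus $\int r_{E_0}^{-1/2}d\mu\le Cr_0^{-1/2}$. Proposition 4.3 applies to the linear function $Rz(t_1)=R\sqrt\hbar\,u_0$, and so passes from $E_0$ to $E_1$.

In a good chart for $E_j$, the functions $u_j$ and $Rz(t_j)$ are holomorphic and $2$-Lipschitz. Solve (2.4) on $[t_j,t_{j+1}]$ with these complex data. By Grönwall's inequality, the solution stays within

$$Ce^{C_1\tau}r_0/R=CR^{-5/8}$$

of the real solution at the centre of the chart. It therefore stays inside the strip of §2.1. Its derivative in the chart variable is at most $CR^{-7/8}$.

So Proposition 4.3 applies to $F=Rz(t_{j+1})$, and also to $F=Z(t)$ for $t\in[t_j,t_{j+1}]$. After at most $n+1$ applications,

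$$\int r_{E^t}^{-1/2}\,d\mu\lesssim r_0^{-1/2}=R^{-1/8}.$$

In a good chart for $E^t$, each $\zeta_i(t)$ with $t_i\le t$ is a holomorphic function of $(Rz(t_i),u_i)$. Its derivative is bounded, since it involves the flow only for time $\tau_0$. The other $\zeta_i(t)$ vanish. Hence $\|d(X_t\circ\phi)\|\le C$.

Lemma 2.1 supplies the remaining hypotheses of Lemma 4.1 for $X_t$, with $A=C$. Thus $\mathsf r_t\ge r_{E^t}/(CN)$, and Markov's inequality gives (4.6).

Finally, the flow of $\mathbf H$ for time at most one is $C$-bi-Lipschitz. It extends holomorphically, with derivative at most $C$, to the complex $2r_0$-neighbourhood of $\mathbb R^{2N}$, because $r_0\ll R^{-1/2}\hbar^{-1/2}$. Lemma 4.1 gives (4.7). ∎

## 5. Proof of Theorem 1

### 5.1 The WKB state

Identify $\mathbb R^{2N}$ with $\mathbb C^N$ by $\alpha=(\text{position}+i\,\text{momentum})/\sqrt2$. Let $a,a^\dagger$ be the annihilation and creation operators. The coherent states $|X\rangle=e^{-|\alpha|^2/2}e^{\alpha\cdot a^\dagger}|0\rangle$ satisfy

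$$|\langle Y|X\rangle|=e^{-|X-Y|^2/4},\qquad(2\pi)^{-N}\int|Y\rangle\langle Y|\,dY=1.$$

Let $\alpha(t,u)$ represent $X_t(u)$, and put $M=\partial\alpha/\partial u$ and $\Delta=\det M$. The Lagrangian property gives

$$M^*M=\tfrac12\,dX_t^T\,dX_t.\tag{5.1}$$

So $\Delta\ne0$, and $2^{N/2}|\Delta|\,du$ is the volume element of the manifold. Fix a continuous branch of $\Delta^{1/2}$.

The pullback of the Poincaré–Cartan form $-\operatorname{Im}(\bar\alpha\cdot d\alpha)-\mathbf H\,dt$ to $(t,u)$-space is closed, and its restriction to $t=0$ vanishes. Let $S$ be its primitive with $S(0,\cdot)=0$. Set $\Phi=e^{iS}|X_t(u)\rangle$ and $b^\dagger=a^\dagger-\bar\alpha$. Then

$$d\Phi=(d\alpha\cdot b^\dagger-i\mathbf H\,dt)\Phi.\tag{5.2}$$

For an amplitude $g(u)$, define

$$I_t[g]=(2\pi)^{-N/4}\int g\,\Delta^{1/2}\,\Phi\,du.$$

We use $g=\chi\sqrt\omega$ with $\chi$ bounded and Lipschitz. The Gaussian factor makes the integrals converge in Schwartz space and justifies the integration by parts below.

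Put

$$\mathcal D_j=\sum_k(M^{-1})_{kj}\,\partial_{u_k},\qquad A_{ij}=\partial_{\bar\alpha_i}\partial_{\alpha_j}\mathbf H,\qquad K_{ij}=\partial_{\bar\alpha_i}\partial_{\bar\alpha_j}\mathbf H,$$

where $k$ runs over the $N$ scalar components of $u$. By (5.1), $|\mathcal Df|$ is $\sqrt2$ times the length of the gradient of $f$ along the manifold. Let $\mathcal R$ be the quantization of the remainder in the second-order Taylor expansion of $\mathbf H$ at $X_t(u)$.

**Lemma 5.1.** *With repeated indices summed,*

$$(i\partial_t-\hat{\mathbf H})I_t[g]=(2\pi)^{-N/4}\int\Big(\tfrac12\Delta\,\mathcal D_j\big(g\Delta^{-1/2}K_{ij}\big)\,b_i^\dagger\Phi-g\Delta^{1/2}\,\mathcal R\Phi\Big)\,du.$$

*Proof.* Hamilton's equation is $i\dot\alpha=\partial_{\bar\alpha}\mathbf H$. Together with (5.2) and $(a-\alpha)\Phi=0$, it gives

$$(i\partial_t-\hat{\mathbf H})\Phi=-\tfrac12\big(K_{ij}b_i^\dagger b_j^\dagger+\operatorname{tr}A\big)\Phi-\mathcal R\Phi.$$

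The linearized equation $i\dot M=AM+K\bar M$ gives

$$i\partial_t\Delta^{1/2}=\tfrac12\big(\operatorname{tr}A+\operatorname{tr}(K\bar MM^{-1})\big)\Delta^{1/2}.$$

By (5.2), $\mathcal D_j(b_i^\dagger\Phi)=b_i^\dagger b_j^\dagger\Phi-(\bar MM^{-1})_{ij}\Phi$. Combining the three identities,

$$(i\partial_t-\hat{\mathbf H})(\Delta^{1/2}\Phi)=-\tfrac12\Delta^{1/2}K_{ij}\,\mathcal D_j(b_i^\dagger\Phi)-\Delta^{1/2}\mathcal R\Phi.$$

Integrate by parts, using Piola's identity $\sum_k\partial_{u_k}(\Delta\,(M^{-1})_{kj})=0$. ∎

### 5.2 Almost orthogonality

Split $V\in\mathbb R^{2N}$ into its system component $V_{\rm s}$ and the rest $V'$, and put

$$\mathsf k(V)=\langle V_{\rm s}\rangle^{-2d-1}e^{-|V'|^2/16}.$$

Then

$$|\langle Y|\Phi\rangle|+|\langle Y|b_i^\dagger\Phi\rangle|+\hbar^{-1/2}|\langle Y|\mathcal R\Phi\rangle|\le C\,\mathsf k(Y-X_t(u)).\tag{5.3}$$

The first two terms are explicit. For the third, translate $X_t(u)$ to the origin. The Taylor remainder depends only on $V_{\rm s}$, and all its derivatives are $O(\sqrt\hbar\langle V_{\rm s}\rangle^3)$. Its quantization maps the system vacuum to a Schwartz function with seminorms $O(\sqrt\hbar)$.

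**Lemma 5.2.** *If $g$ vanishes outside $\{\mathsf r_t\ge10\}$, or if $t=0$, then*

$$\Big\|\int\mathsf k(Y-X_t(u))\,|g|\,|\Delta|^{1/2}du\Big\|_{L^2(dY)}\lesssim\|g\|_{L^2}.$$

*In particular, $\|I_t[g]\|\lesssim\|g\|_{L^2}$.*

*Proof.* If a unit ball meets $X_t(\{\mathsf r_t\ge10\})$, its whole intersection with the manifold lies in one good chart and has volume at most $C^N$. At $t=0$ this volume bound holds for every unit ball, since the manifold is a plane. Averaging over unit balls gives

$$\sup_Y\int_{g\ne0}\mathsf k(Y-X_t(u))\,|\Delta|\,du\lesssim1.$$

Now use the Cauchy–Schwarz inequality and $\int\mathsf k\lesssim1$. ∎

### 5.3 Propagation

Let $\Psi_t$ be the exact solution of the Schrödinger equation for $\hat{\mathbf H}$ with $\Psi_0=I_0[\sqrt\omega]$. Define the cutoff

$$\chi_s=\min\{1,(\mathsf r_s/r_1-1)_+\}.$$

**Proposition 5.3.** *For $t\le t_*$, we have $\|\Psi_t-I_t[\chi_t\sqrt\omega]\|\lesssim R^{-1/32}$.*

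*Proof.* Fix $s$, let $g=\chi_s\sqrt\omega$, and consider a time $t'$ with $|t'-s|\le1$. By (4.7), $\mathsf r_{t'}\ge r_1/(CN)$ on the support of $g$. There we have

$$|\mathcal D\chi_s|+|\mathcal D\log(\omega/\Delta)|\lesssim r_1^{-1},\qquad|\mathcal DK_{ij}|\lesssim\sqrt\hbar.$$

The bound for $\chi_s$ follows from (4.1) and the bi-Lipschitz property of the flow. For the logarithm, observe that in a good chart

$$\frac\omega\Delta=\frac m{\det(\partial\alpha/\partial y)}.$$

Apply Cauchy's estimates to $m$ and $\partial\alpha/\partial y$, using (G2) and (G1). The matrix $\partial\alpha/\partial y$ has bounded inverse by (5.1).

Lemmas 5.1 and 5.2 and (5.3) now give

$$\|(i\partial_{t'}-\hat{\mathbf H})I_{t'}[g]\|\lesssim r_1^{-1}.$$

Divide $[0,t]$ into at most $L^2$ intervals of length at most one. On each interval use the cutoff of its right endpoint. By (4.6), $\|(1-\chi_s)\sqrt\omega\|_{L^2}\lesssim R^{-1/32}$. By Lemma 5.2, introducing the first cutoff and each later change of cutoff cost $\lesssim R^{-1/32}$. Duhamel's formula and unitarity add these errors. ∎

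### 5.4 The Husimi density of the total state

Let $\mathbf Q(Y)=(2\pi)^{-N}|\langle Y|\Psi_t\rangle|^2$, and define its classical counterpart

$$\mathbf C(Y)=\pi^{-N}\int e^{-|Y-X_t(u)|^2}\,d\mu(u).$$

Let $\mathcal T$ be the $L$-neighbourhood of $X_t(\{\mathsf r_t\ge3r_1\})$.

**Proposition 5.4.** *We have $\int_{\mathcal T}|\mathbf Q-\mathbf C|\lesssim R^{-1/32}$ and $\int_{\mathcal T^c}\mathbf C\lesssim R^{-1/16}$.*

*Proof.* The second bound follows from (4.6) and the Gaussian tail.

Fix $Y\in\mathcal T$. Choose $X_*=X_t(u_*)$ within distance $L$ of $Y$, with $\mathsf r_t(u_*)\ge3r_1$, and take a good chart of radius $2r_1$ at $u_*$. On the real ball $|y|\le8L$ we have $\chi_t=1$. By (G3), every point of the manifold outside this part of the chart is at distance at least $3L$ from $Y$.

Put $\Gamma_1=d\Gamma(0)$ and $j_1=\det(\Gamma_1^T\Gamma_1)^{1/2}\asymp1$. On $|y|\le8L$, Cauchy's estimates give

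$$|\Gamma(y)-X_*-\Gamma_1y|\lesssim r_1^{-1}.$$

They also show that $m$ and $\det(\partial\alpha/\partial y)$ are constant there up to relative errors $\lesssim r_1^{-1}$.

To control the phase, translate $X_*$ to the origin. By (5.2), $\langle\Phi,d_y\Phi\rangle=0$, and this identity survives the unitary translation. So the phase still has differential $-\operatorname{Im}(\bar\alpha\cdot d\alpha)$ in the translated coordinates. That form vanishes on the Lagrangian plane $\Gamma_1\mathbb R^N$. Hence, up to one constant phase, the translated vector $\Phi$ equals $|\Gamma_1y\rangle$ with error $\lesssim r_1^{-1}$.

In the chart, $\sqrt\omega\,\Delta^{1/2}du$ equals $|m|^{1/2}\det(\partial\alpha/\partial y)^{1/2}dy$, again up to a constant phase. Let $\mathsf d$ be the distance from $Y-X_*$ to $\Gamma_1\mathbb R^N$. Rotating this plane to the position plane by an element of $U(N)$, we compute

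$$\Big|\int\langle Y-X_*|\Gamma_1y\rangle\,dy\Big|=\frac{(4\pi)^{N/2}}{j_1}e^{-\mathsf d^2/2},\qquad\int e^{-|Y-X_*-\Gamma_1y|^2}dy=\frac{\pi^{N/2}}{j_1}e^{-\mathsf d^2}.$$

Since $|\det(\partial\alpha/\partial y)(0)|=2^{-N/2}j_1$, the linearized quantum and classical densities are both equal to

$$\mathbf K(Y)=\pi^{-N/2}|m(0)|\,j_1^{-1}e^{-\mathsf d^2}.$$

To sum the errors, put $w(Y)=\mu\{u:|X_t(u)-Y|<2L\}$. Then $|m(0)|\lesssim w(Y)$, so $\mathbf K\lesssim w$, and $\int w\,dY\lesssim1$. Write $\mathbf A(Y)=(2\pi)^{-N/2}|\langle Y|I_t[\chi_t\sqrt\omega]\rangle|$. On $\mathcal T$ we have shown that

$$|\mathbf A-\sqrt{\mathbf K}|\lesssim\frac{\sqrt w}{r_1}+e^{-L^2}f_1,\qquad|\mathbf C-\mathbf K|\lesssim\frac w{r_1}+e^{-L^2}f_2.$$

The terms with $f_1$ and $f_2$ account for points at distance at least $3L$ from $Y$. We have $\|f_1\|_{L^2}\lesssim1$ by Lemma 5.2, and $\|f_2\|_{L^1}\lesssim1$ by Gaussian integration.

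Thus $\int_{\mathcal T}|\mathbf A^2-\mathbf C|\lesssim r_1^{-1}$. Proposition 5.3 allows us to replace $\mathbf A^2$ by $\mathbf Q$. ∎

### 5.5 Tracing out the environment

Write $\omega=\omega_0\otimes\omega_{\rm env}$. Up to a constant phase, $\Psi_0$ is the tensor product of

$$\Xi=(2\pi)^{-d/2}\int\sqrt{\omega_0(Z)}\;|\bar Z\rangle\otimes|Z\rangle\,dZ$$

and the convolution of $\sqrt{\omega_{\rm env}}$ with a standard Gaussian density. The second factor differs from $\sqrt{\omega_{\rm env}}$ by $O(\sqrt N/R)$ in $L^2$. With the factor $\sqrt{\omega_{\rm env}}$, tracing out the environment is exactly averaging (2.3) over $w$.

Pairing $\Xi$ with a coherent state of the reference system gives

$$(2\pi)^{-d/2}\langle\bar Z'|\Xi\rangle=(2\pi)^{-d}\int\sqrt{\omega_0(Z)}\;|Z\rangle\langle Z|Z'\rangle\,dZ=\sqrt{\omega_0(Z')}\,|Z'\rangle+O(1/R).$$

The error is measured in $L^2(dZ';L^2(\mathbb R^d))$. The bound follows from the resolution of the identity and $\|\sqrt{\omega_0}(\cdot+v)-\sqrt{\omega_0}\|_{L^2}\le|v|/R$.

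In particular $\int\mathbf Q=1+O(\sqrt N/R)$. Proposition 5.4 therefore also bounds the mass of $\mathbf Q$ outside $\mathcal T$, and

$$\|\mathbf Q-\mathbf C\|_{L^1}\lesssim R^{-1/32}.$$

Integrate out the environment variables, and denote the reference and system variables by $(\bar Z',Z)$. Up to $O(\sqrt N/R)$ in $L^1$, the marginal of $\mathbf Q$ is $\omega_0(Z')\,\mathsf Q_t^{Z'}(Z)$, written in rescaled coordinates. The marginal of $\mathbf C$ is

$$\pi^{-2d}\int\omega_0(u_0)\,e^{-|Z'-u_0|^2}\,\mathbb E_w\,e^{-|Z-Z(t)|^2}\,du_0.$$

Replacing $\omega_0(u_0)$ by $\omega_0(Z')$ costs $O(1/R)$ in $L^1$ and gives $\omega_0(Z')\,\mathsf C_t^{Z'}(Z)$. Hence

$$\int\omega_0(Z')\,\delta_t(\sqrt\hbar Z')\,dZ'\lesssim R^{-1/32}=\hbar^{\varepsilon/128}.$$

By (2.2), choosing $c$ small gives (2.1). This proves Theorem 1. ∎

## 6. Proof of Theorem 2

The idea is that the squared norm of an evolved observable is an expectation value in an echo experiment, to which Theorem 1 also applies.

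Let $\mathcal Q_{s,t}$ be the Heisenberg propagator on periodic Weyl symbols, so that $\mathcal Q_{0,t}=\mathcal Q_{0,s}\mathcal Q_{s,t}$. On a quadratic interval it equals the classical propagator. On a periodic interval its generator is $\frac D2\nabla^2$ plus the Moyal bracket with $H=\sum_mH_me^{2\pi im\cdot z}$. Up to an overall sign, this bracket acts by

$$e^{2\pi ik\cdot z}\longmapsto\frac2\hbar\sum_mH_m\sin(2\pi^2\hbar\,m\cdot Jk)\,e^{2\pi i(k+m)\cdot z}.$$

It is bounded on every Sobolev space, skew-adjoint on $L^2(\mathbb T^{2d})$, and annihilates constants.

Consequently $\mathcal Q_{s,t}$ and $\mathcal C_{s,t}$ are $L^2$ contractions that fix constants. Their adjoints are the corresponding propagators for the reversed Hamiltonian $-H(s+t-\cdot)$, with the same diffusion.

Write $G$ also for convolution with $G$. Then

$$\int a\,\mathsf Q_t^z=(G\mathcal Q_{0,t}Ga)(z),\qquad\int a\,\mathsf C_t^z=(G\mathcal C_{0,t}Ga)(z).$$

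Subtract the mean of $a$, so that $\|a\|_2\le1$ and $\|a\|_\infty\le2$. For $t\le T$, the required bound follows from Theorem 1.

For $t>T$, put $\mathcal Q=\mathcal Q_{t-T,t}$ and $\mathcal C=\mathcal C_{t-T,t}$. The operators $\mathcal Q^*\mathcal Q$ and $\mathcal C^*\mathcal C$ are the propagators of a single Hamiltonian satisfying (1.1), run for time $2T\le t_*$. Theorem 1 gives

$$\|\mathcal QGa\|_2^2=\langle a,G\mathcal Q^*\mathcal QGa\rangle\le\|\mathcal CGa\|_2^2+C\hbar^{\varepsilon/200}\le\kappa^2+C\hbar^{\varepsilon/200}.$$

By contraction, $\|G\mathcal Q_{0,t}Ga\|_2\le\kappa+C\hbar^{\varepsilon/400}$ and $\|G\mathcal C_{0,t}Ga\|_2\le\kappa$. This proves the inequality.

For the last assertion we use the following consequence of the spectral stability theorem of Gouëzel and Liverani [9, §2]. Fix a smooth volume-preserving Anosov diffeomorphism of the torus. Let $\mathcal P$ be the Markov operator of a random volume-preserving diffeomorphism with values in a sufficiently small smooth neighbourhood of it. Then there are $C$, $r$ and $\theta<1$, independent of the perturbation, such that

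$$|\langle f,\mathcal P^kg\rangle|\le C\theta^k\|f\|_{C^r}\|g\|_{C^r}\qquad\text{for mean-zero }f,g.$$

Condition the noise on the event that $\sqrt D\,W$ moves by at most $D^{1/4}$ within each period. The period maps are then independent perturbations of this kind. The excluded event has probability $O(e^{-D^{-1/2}/C})$ per period. By parabolic energy estimates, one period of the classical propagator, or of its adjoint, maps $L^2$ to $C^r$ with norm at most $CD^{-C}$. Therefore

$$\kappa\le CD^{-C}\big(\theta^{T/C}+Te^{-D^{-1/2}/C}\big).$$

This is $O(\hbar^\infty)$, because $T/L\to\infty$ and $\hbar^{2-\varepsilon}\le D\le\hbar^\varepsilon$. ∎

## 7. Proof of Theorem 3

In this section write $Z=(X,P)=z/\sqrt\hbar$. The diffusion constant in these units is $\gamma=D/\hbar$. Both examples implement a diffraction grating.

### 7.1 The grating

Apply $e^{-i\cos(\nu X+\theta)}$ to the coherent state centred at $(X_0,P_0)$. The corresponding classical map is $P\mapsto P+\nu\sin(\nu X+\theta)$. Test the two smoothed distributions against $\cos(2\pi(P-P_0)/\nu)$.

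The operator $e^{2\pi i\hat P/\nu}$ commutes with the grating, so the quantum expectation is $e^{-2\pi^2/\nu^2}$. The classical expectation is

$$e^{-2\pi^2/\nu^2}\,\mathbb E\cos\big(2\pi\sin(\nu X+\theta)\big),\qquad X\sim\mathcal N(X_0,\tfrac12).$$

As $\nu\to\infty$, this tends to the Bessel value $J_0(2\pi)=0.220\ldots$, uniformly in $X_0$ and $\theta$. Fix $\nu_0$ so that the two expectations differ by at least $\frac34$ for all $\nu\ge\nu_0$.

Two bounds control the effect of noise. If $\psi_s$ is the noiseless quantum solution and $Y(s)$ is any real curve, Duhamel's formula gives

$$\big\|\rho_t-|\psi_t\rangle\langle\psi_t|\big\|_1\le2\gamma\int_0^t\sum_a\|(\hat Z_a-Y_a(s))^2\psi_s\|\,ds.\tag{7.1}$$

Classically, if the noise displaces the endpoint by $\Delta Z$, the smoothed law changes in $L^1$ by at most $C\,\mathbb E\min(1,|\Delta Z|)$.

### 7.2 Part 1

Let $K=\nu_0/\sqrt\hbar$. Use $H=xp$ for time $\log K$, then $H=\hbar\cos x$ for time one, and then $H=-xp$ for time $\log K$. Without noise, the net evolution is the grating with $\nu=\nu_0$.

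In (7.1), let $Y(s)$ be the centre transported by the linear part of the flow. The integral is $O(K^2)$, so the quantum error is $O(D/\hbar^2)$.

Classically, pull everything back by this linear flow. The noise has total variance $O(\gamma K^2)$, and the remaining vector field has Lipschitz constant $\nu_0^2$ and acts for time one. The classical error is therefore $O(\sqrt D/\hbar)$. For small $c_0$, the two errors sum to less than $\frac14$. ∎

### 7.3 Part 2

We build the grating from polynomial gates, so that the state never has to become macroscopic. Put $R=\hbar^{-\varepsilon}$, so that the centres satisfy $|Z_0|\le R$. Exponents in bounds of the form $R^C$ below are independent of $\varepsilon$.

**The ideal circuit.** Let $T_m$ be the Chebyshev polynomials and $F_k$ the Fibonacci numbers. The Fibonacci trace map

$$\Theta(a,b,c)=(b,c,2bc-a)$$

preserves volume and has a polynomial inverse. It sends $(T_{F_k},T_{F_{k+1}},T_{F_{k+2}})$ to the next such triple. Choose $k=O(\log R)$ with $M:=F_{k+3}\in[4\nu_0R,8\nu_0R]$, and let $A$ be a large constant. Perform these operations:

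1. Rescale the positions to $s=(X_1/4R,\ R^{-A}X_2,\ R^{-A}X_3)$.
2. Add $s_1$ to $s_2$, and add $2s_1^2-1$ to $s_3$.
3. Apply $\Theta^k$.
4. Multiply the wave function by $e^{-is_3}$.
5. Undo steps 3, 2 and 1.

Changes of position variables act unitarily on wave functions, and by cotangent lift classically. The net quantum operation is multiplication by $e^{-iV(X)}$ for a polynomial $V$. The net classical operation is $P\mapsto P-\nabla V(X)$.

Suppose $|X|\le2R$. After step 2, the position is within $O(R^{1-A})$ of $(T_1,T_1,T_2)(X_1/4R)$, whose orbit under $\Theta$ stays in $[-1,1]^3$. Along bounded orbits, the derivatives of any fixed order of $\Theta^{\pm j}$, $j\le k$, are at most $R^C$. So for large $A$ the actual orbit stays in $[-2,2]^3$, and

$$V(X)=\cos\big(M\arccos(X_1/4R)\big)+O(1/R)\qquad\text{in }C^1(\{|X|\le2R\}).$$

Taylor expansion about the centre of the coherent state shows that the circuit acts on it, up to $o(1)$, as a grating in $X_1$ with $\nu\in[\nu_0,3\nu_0]$. The ideal discrepancy is therefore at least $\frac34-o(1)$.

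Cut the initial wave function off smoothly to $|X|\le2R$, at a cost $O(\hbar^\infty)$. The same derivative bounds give

$$\|\hat Z^\beta\psi\|\le R^C\qquad(|\beta|\le4)\tag{7.2}$$

throughout the circuit.

**Implementation.** The two rescalings take time $O(\log R)$ with quadratic Hamiltonians. The rest of the circuit consists of $O(\log R)$ gates. Each is a bounded linear change of positions, a unit phase-space translation, or a shear generated by $\pm2P_iX_jX_l$ with $j,l\ne i$.

The first two kinds take bounded time with quadratic or linear Hamiltonians. A reflection of one position variable is implemented by a rotation through $\pi$ in its phase plane.

For a shear, first apply the linear squeeze that multiplies the commuting variables $P_i,X_j,X_l$ by $\hbar^{-1/6}$. This takes time $L/6$. Next apply

$$H=\pm2\,\vartheta(p_i)\vartheta(x_j)\vartheta(x_l)$$

for time one, where $\vartheta\in C_c^\infty(\mathbb R)$ equals the identity on $[-1,1]$. Then undo the squeeze. Without the cutoff $\vartheta$, this gives exactly the desired shear. All these Hamiltonians lie in a fixed class (1.1), and the total time is $O(L^2)$.

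**Quantum errors.** During the squeezes, (7.2) gains a factor of at most $\hbar^{-|\beta|/6}$. The cutoff changes $H/\hbar$ by a function of commuting variables bounded by $C\hbar(P_i^4+X_j^4+X_l^4)$. Duhamel's formula, as in (7.1), bounds the total error from cutoff and noise by

$$CL^2R^C\big(\hbar^{1/3}+D\hbar^{-4/3}\big).$$

**Classical errors.** Work in coordinates in which the auxiliary squeezes are undone. With probability $1-o(1)$, the initial point satisfies $|Z|\le2R$, and the noise accumulated within each gate is at most $LR^C\sqrt\gamma\,\hbar^{-1/6}$.

Between the two rescalings, the ideal trajectory has bounded positions and momenta at most $R^{C_2}$, for some constant $C_2$. Use the norm $|X|+R^{-C_2}|P|$. In a unit neighbourhood of the trajectory, the linear gates and the shear vector fields have bounded Lipschitz constants in this norm. The cutoff is inactive there, because $\hbar^{1/3}R^C\ll1$ for small $\varepsilon$.

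Over $O(\log R)$ gates, Grönwall's inequality amplifies errors by at most $R^C$. For small $\varepsilon$, the noisy trajectory therefore stays in this neighbourhood, and its endpoint is displaced by at most

$$L^CR^C(D\hbar^{-4/3})^{1/2}.$$

If $D\le\hbar^{4/3+\eta}$ and $\varepsilon$ is small in terms of $\eta$, all these errors tend to zero. Hence $\delta_t(z)\ge\frac34-o(1)$, uniformly for $|z|\le\hbar^{1/2-\varepsilon}$. ∎

## References

1. F. Hernández, D. Ranard and C. J. Riedel, *Classical correspondence beyond the Ehrenfest time for open quantum systems with general Lindbladians*, arXiv:2307.05326; and *Ehrenfest's theorem beyond the Ehrenfest time*, arXiv:2306.13717.
2. F. Hernández, D. Ranard and C. J. Riedel, *The threshold for quantum-classical correspondence is $D\sim\hbar^{4/3}$*, arXiv:2512.17623.
3. J. Galkowski and M. Zworski, with an appendix by Z. Huang and M. Zworski, *Classical–quantum correspondence in Lindblad evolution*, arXiv:2403.09345.
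4. Z. Li, *Long time quantum–classical correspondence for open systems in trace norm*, arXiv preprint (2024).
5. H. F. Smith, *Lindblad evolution with subelliptic diffusion*, arXiv:2601.04489.
6. W. H. Zurek and J. P. Paz, *Decoherence, chaos, and the second law*, Phys. Rev. Lett. 72 (1994), 2508; W. H. Zurek, *Decoherence, einselection, and the quantum origins of the classical*, Rev. Mod. Phys. 75 (2003), 715.
7. A. R. Kolovsky, *Condition of correspondence between quantum and classical dynamics for a chaotic system*, Phys. Rev. Lett. 76 (1996), 340.
8. A. Fannjiang, S. Nonnenmacher and L. Wołowski, *Relaxation time of quantized toral maps*, Ann. Henri Poincaré 7 (2006); arXiv:math-ph/0406055.
9. S. Gouëzel and C. Liverani, *Banach spaces adapted to Anosov systems*, Ergodic Theory Dynam. Systems 26 (2006); arXiv:math/0405278.
10. Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
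11. D. Borthwick, T. Paul and A. Uribe, *Legendrian distributions with applications to relative Poincaré series*, Invent. Math. 122 (1995).
12. T. Swart and V. Rousse, *A mathematical justification for the Herman–Kluk propagator*, Comm. Math. Phys. 286 (2009).
13. D. Gale and H. Nikaidô, *The Jacobian matrix and global univalence of mappings*, Math. Ann. 159 (1965).
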